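\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{review}[theorem]{Review}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{application}[theorem]{Application}
\numberwithin{equation}{section}

\newcommand{\Sph}{\mathbb{S}}
\newcommand{\SW}{\mathbb{S}W}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Witt}{\mathbb{W}}
\newcommand{\Einf}{\mathbb{E}_\infty}
\newcommand{\Fin}{\mathrm{Fin}_*}
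\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Map}{Map}

\begin{document}

\title{Commutative affine group schemes over the sphere spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which flat affine commutative group schemes lift to the sphere spectrum. No finiteness condition is imposed, and the lift is only required to be commutative in the $\Einf$ sense. A group lifts exactly when, at each prime, it is the product of a group of multiplicative type and a group with perfect reduction. In particular the group of Witt vectors does not lift, although it passes the known test given by lifts of Frobenius. We also find the first Postnikov stage of the sphere over which it fails to exist: it is the stem of $\beta_1$ at odd primes and the stem of $\nu$ at the prime $2$. The proofs use a Verschiebung constructed from the Tate diagonal.
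\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is concerned with the problem of lifting group schemes from the integers to the sphere spectrum $\Sph$. The multiplicative group has a flat lift, the spectrum of the group ring $\Sph[\Z]$, and the additive group has none. We solve the problem for all flat affine commutative groups. The main point is that a commutative group over the sphere carries a lift of its Verschiebung, and that this lift has to commute with the lift of Frobenius.

\subsection{Frobenius as an obstruction}

Lurie showed, by means of a power operation, that the formal additive group is not defined over $\Sph$ \cite[1.6.20]{Lurie}. A systematic obstruction was found by Carmeli, Nikolaus and Yuan \cite{CNY}. If $R$ is a connective $\Einf$-ring whose homology is concentrated in degree zero, then each $p$-completion of $\pi_0R$ is naturally a $\delta$-ring; in the torsion-free case this means that it has a lift of Frobenius. Szafarczyk \cite{Sz} extended this to schemes and used it to exclude the group schemes $\Ga$ and $\mathrm{GL}_n$, $n\geq 2$. Among the questions he leaves open are when morphisms lift, and which other schemes lift.

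For group schemes this obstruction leaves a basic case undecided. Let $\Witt$ be the group of $p$-typical Witt vectors. Its ring of functions is the free $\delta$-ring on one generator, and its group law is a map of $\delta$-rings \cite{Joyal}. So $\Witt$ passes the test. It even has a lift to the $K(1)$-local sphere, given by the free $K(1)$-local $\Einf$-ring on one generator (see Section \ref{sec:existence}). It is therefore a natural candidate to replace the missing additive group over $\Sph$, and complex $K$-theory cannot rule it out.

\subsection{The results of this paper}

Let $k$ be a perfect field of characteristic $p$ and $\SW(k)$ its ring of spherical Witt vectors, so that $\SW(\Fp)$ is the $p$-complete sphere $\Sph_p$. The terms used in the next statement are defined in Notation \ref{notation}.

\begin{theorem}[See Section \ref{sec:proofA}]\label{thmA}
Let $G$ be a flat affine commutative $p$-adic formal group scheme over $W(k)$. The following are equivalent.
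\begin{enumerate}
\item[(i)] $G$ lifts to a flat commutative group over $\SW(k)$.
\item[(ii)] $G$ lifts to a flat strictly commutative group over $\SW(k)$.
\item[(iii)] The Frobenius and the Verschiebung of $G_k$ have lifts to $G$ that commute with each other.
\item[(iv)] $G\cong G'\times G''$, where $G'_k$ is of multiplicative type and $G''_k$ is a perfect scheme.
\end{enumerate}
In particular $\Witt$ does not lift.
\end{theorem}

The usual operators $F$ and $V$ on Witt vectors are defined over $\Z$, but they commute only in characteristic $p$. The theorem says that this defect cannot be repaired by choosing other lifts, and that the sphere detects it. Our second result says where it is detected. Put
\[
b=2p^2-2p-2 \quad (p \text{ odd}),\qquad\qquad b=3\quad (p=2).
\]
This is the stem of the element $\beta_1$, respectively of $\nu$.

\begin{theorem}[See Propositions \ref{prop:exists} and \ref{prop:notexists}]\label{thmB}
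The group $\Witt$ lifts to a flat commutative group over $\tau_{\leq n}\Sph_p$ if and only if $n<b$.
\end{theorem}

For comparison, $\Ga$ ceases to exist at the stem $2p-3$ of $\alpha_1$ (Remark \ref{rem:Ga}). The passage from $\alpha_1$ to $\beta_1$ is an instance of the Mahowald invariant.

\begin{application}[Groups over the integers]
In Section \ref{sec:integers} we deduce that a flat affine commutative group scheme over $\Z$ lifts to $\Sph$ if and only if each of its $p$-adic completions satisfies condition (iv).
\end{application}

\begin{application}[Other bases]
Enlarging the sphere by a flat extension does not help. In Section \ref{sec:bases} we show that, over any flat $\Sph$-algebra, the fibers in characteristic $p$ of a flat affine commutative group are products of groups of multiplicative type and perfect groups.
\end{application}

\begin{remark}
Our results concern groups together with their coherently commutative group law. We do not address the question, recorded in \cite{Sz}, of lifting the free $\delta$-ring as a ring alone. Nor do we claim that lifts are unique.
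\end{remark}

\noindent\textbf{Relation to earlier work.}
The lift of Frobenius that we use is the Tate-valued Frobenius of Nikolaus and Scholze \cite{NS}, made into an endomorphism through the Segal conjecture as in \cite{Yuan,CNY,Sz}. The dual operator on $\Einf$-coalgebras is also known, as the coalgebra Frobenius; see \cite{Yuan,BB}. What we add is the interaction of the two on a Hopf algebra. The implication (iii)$\Rightarrow$(iv) is an analogue, without finiteness hypotheses, of the classical characterization of canonical lifts of ordinary abelian varieties \cite[Appendix]{Messing}. The lifts in (iv)$\Rightarrow$(ii) are assembled from spherical Witt vectors \cite{Lurie} and group rings, and special cases are known; for spectral lifts of Cartier duals of formal groups see \cite{Moulinos}. The use of a power operation in Section \ref{sec:truncated} follows Lurie's argument for the additive group. The existence half of Theorem \ref{thmB} is a direct consequence of work of McClure and Hopkins \cite{BMMS,Hopkins}.

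\begin{notation}\label{notation}
Until Section \ref{sec:complements}, all tensor products and direct sums are $p$-completed.
\begin{enumerate}
\item[a)] A \emph{group over $W(k)$} is $G=\Spf A$, where $A$ is a $p$-complete, $p$-torsion-free, commutative and cocommutative Hopf algebra over $W(k)$. We write $\bar A=A/p$ and $G_k=\Spec\bar A$. The counit is $\varepsilon$, the $p$-fold comultiplication is $\Delta^{(p)}\colon A\to A^{\otimes p}$, and $[p]\colon A\to A$ is induced by multiplication by $p$ on $G$. For $a\in A$ we let $a_{(i)}\in A^{\otimes p}$ be the copy of $a$ in the $i$-th factor. The Frobenius of $W(k)$ is $\sigma$.

\item[b)] For a perfect $\Fp$-algebra $B$, the $p$-complete connective $\Einf$-ring $\SW(B)$ satisfies $\SW(B)\otimes\Fp\simeq B$ and $\pi_0\SW(B)=W(B)$. For every $p$-complete connective $\Einf$-ring $R$ we have $\Map(\SW(B),R)\simeq\Hom(B,\pi_0R/p)$ \cite[5.2.5, 5.2.7]{Lurie}. Hence $\SW$ takes tensor products over $k$ to tensor products over $\SW(k)$.

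\item[c)] Let $\Lambda$ be a $p$-complete connective $\Einf$-ring with $\pi_0\Lambda=W(k)$. A $\Lambda$-module is \emph{flat} if it is equivalent to $\Lambda[J]=\bigoplus_J\Lambda$ for some set $J$. By Nakayama's lemma, a $p$-complete connective module $M$ is flat if and only if $M\otimes_\Lambda k$ is discrete, and then any lift of a basis of $M\otimes_\Lambda k$ is a basis of $M$.

\item[d)] A \emph{flat commutative group over $\Lambda$} is a functor $R^\bullet$ from $\Fin^{\mathrm{op}}$ to flat $\Einf$-$\Lambda$-algebras with two properties. If $R=R^{\langle 1\rangle}$, the Segal maps $R^{\otimes_\Lambda m}\to R^{\langle m\rangle}$ are equivalences, and the bialgebra $A=\pi_0R$ has an antipode. We call $R$ a \emph{lift} of $\Spf A$. A \emph{strictly commutative} group is a functor preserving finite coproducts from lattices to flat $\Einf$-$\Lambda$-algebras. It gives a commutative group by restriction along $\langle m\rangle\mapsto\Z^m$.

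\item[e)] $C(t_1,\dots,t_m)$ is the integral polynomial $\big((t_1+\dots+t_m)^p-t_1^p-\dots-t_m^p\big)/p$.
\end{enumerate}
\end{notation}

\section{Frobenius and Verschiebung over the sphere}

\subsection{Review of commutative groups in characteristic $p$}

\begin{review}\label{review}
We refer to \cite[IV, \S3]{DG} and \cite{Waterhouse}. Let $\bar A$ be a commutative and cocommutative Hopf algebra over $k$, and $\bar F(a)=a^p$.
\begin{enumerate}
\item[1)] The map $a\mapsto a^{\otimes p}$ is a bijection from $\bar A$ to the Tate cohomology group $\hat H^0(C_p,\bar A^{\otimes p})$. The \emph{Verschiebung} $\bar V\colon\bar A\to\bar A$ is defined by the equation
\[
\Delta^{(p)}(a)=\bar V(a)^{\otimes p}\quad\text{in }\hat H^0(C_p,\bar A^{\otimes p}).
\]
It is $\sigma^{-1}$-linear, it preserves every subcoalgebra, and $\bar F\bar V=[p]$.

\item[2)] The group $\Spec\bar A$ is the product of a group of multiplicative type and a unipotent group. On the ring of the first, $\bar V$ is bijective. In the augmentation ideal of the second, every element is killed by a power of $\bar V$.

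\item[3)] If $\Spec \bar A$ is unipotent, a map of coalgebras out of $\bar A$ that preserves the unit and is injective on primitive elements is injective.

\item[4)] $\bar A$ is the filtered union of its finite-dimensional subcoalgebras, and also of its finitely generated Hopf subalgebras. If $\bar A$ is reduced, the latter are smooth over $k$.
\end{enumerate}
\end{review}

The following computation will be used twice.

\begin{lemma}\label{lem:carry}
Let $x\in\bar A$ be primitive and let $y\in\bar A$ satisfy
\[
\Delta^{(p)}(y)=y_{(1)}+\dots+y_{(p)}+C(x_{(1)},\dots,x_{(p)}).
\]
Then $\bar V(x)=0$ and $\bar V(y)=-x$.
\end{lemma}

\begin{proof}
The sums $\sum x_{(i)}$ and $\sum y_{(i)}$ are norms. The only monomial of degree $p$ in $t_1,\dots,t_p$ fixed by $C_p$ is $t_1\cdots t_p$, and its coefficient in $C$ is $(p-1)!\equiv-1$. The other monomials form free orbits and contribute a norm.
\end{proof}

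\subsection{Flat modules and the Tate construction}

We use the following facts from \cite{NS}. The Tate diagonal $X\to (X^{\otimes p})^{tC_p}$ is a lax symmetric monoidal natural transformation \cite[III.3.1]{NS}. It is a $p$-completion when $X$ is bounded below \cite[III.1.7]{NS}. The Tate construction of a bounded below spectrum does not change under $p$-completion \cite[I.2.9]{NS}.

For a flat $\Lambda$-module $M$ we put $T(M)=(M^{\otimes_\Lambda p})^{tC_p}$ and write
\[
D\colon M\longrightarrow (M^{\otimes p})^{tC_p}\longrightarrow T(M)
\]
for the map given by the Tate diagonal. It is a map of $\Einf$-rings if $M$ is an $\Einf$-$\Lambda$-algebra. If $M=\Lambda[J]$, then $M^{\otimes_\Lambda p}=\Lambda[J^p]$. The group $C_p$ acts freely off the diagonal of $J^p$, so
\begin{equation}\label{eq:T}
T(\Lambda[J])\simeq \Lambda[J]^{tC_p},
\end{equation}
where the action on the right is trivial.

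\begin{lemma}\label{lem:segal}
If $M$ is a flat $\Sph_p$-module with the trivial action, the canonical map $\mathrm{can}\colon M\to M^{tC_p}$ is an equivalence.
\end{lemma}

\begin{proof}
Let $M=\Sph_p[J]$. Under \eqref{eq:T} the maps $D$ and $\mathrm{can}$ agree on each summand, by naturality and because both are the unit map when $J$ is a point. The map $D$ is an equivalence.
\end{proof}

\subsection{The two operators}

\begin{construction}\label{con:F}
Let $R$ be a flat $\Einf$-algebra over $\Sph_p$. Its \emph{Frobenius} is the $\Einf$-map
\[
F\colon R\longrightarrow (R^{\otimes p})^{tC_p}\longrightarrow R^{tC_p}\xrightarrow{\ \mathrm{can}^{-1}\ }R,
\]
where the middle arrow is given by multiplication. It commutes with all $\Einf$-maps between flat $\Sph_p$-algebras. Mapping $\pi_0R^{tC_p}$ to $\hat H^0(C_p,\pi_0R/p)=\pi_0R/p$, we see that $F(a)\equiv a^p \pmod p$ on $\pi_0R$. In particular $F$ induces $\sigma$ on $\pi_0\SW(k)$, and is an automorphism of $\SW(k)$.
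\end{construction}

For the rest of this section $\Lambda=\SW(k)$. Flat $\Lambda$-modules are flat over $\Sph_p$.

\begin{lemma}\label{lem:D}
For every flat $\Lambda$-module $M$, the map $D\colon M\to T(M)$ is an equivalence.
\end{lemma}

\begin{proof}
Let $M=\Lambda[J]$. By \eqref{eq:T} and Lemma \ref{lem:segal} the target is $\Lambda[J]$. By naturality for the inclusions of the summands, $D$ is then a sum of copies of the automorphism $F$ of $\Lambda$.
\end{proof}

\begin{construction}\label{con:V}
Let $R$ be a flat commutative group over $\Lambda$. The active map $\langle p\rangle\to\langle 1\rangle$ is invariant under $C_p$, so it gives an $\Einf$-map
\[
v\colon R\longrightarrow (R^{\otimes_\Lambda p})^{hC_p}\longrightarrow T(R).
\]
The \emph{Verschiebung} of $R$ is the $\Einf$-map $V=D^{-1}\circ v\colon R\to R$. It commutes with maps of commutative groups. For the trivial group $R=\Lambda$ it is the inverse of $F$.

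Reduction to $k$ gives a ring map $\pi_0T(R)\to\hat H^0(C_p,\bar A^{\otimes p})$, under which
\begin{equation}\label{eq:reduction}
D(a)\longmapsto \bar a^{\otimes p},\qquad\qquad v(a)\longmapsto\Delta^{(p)}(\bar a)=\bar V(\bar a)^{\otimes p}.
\end{equation}
The map $v$ and the formulas \eqref{eq:reduction} make sense over any base $\Lambda$ as in Notation \ref{notation}.
\end{construction}

We can now give the precise meaning of condition (iii).

\begin{definition}\label{def:pair}
Let $G=\Spf A$ be a group over $W(k)$. A \emph{commuting pair} on $G$ consists of a $\sigma$-linear ring endomorphism $F$ and a $\sigma^{-1}$-linear ring endomorphism $V$ of $A$. They are required to be compatible with the comultiplication and the counit, to reduce to $\bar F$ and $\bar V$, and to satisfy $FV=VF$.
\end{definition}

\begin{proposition}\label{prop:pair}
A lift of $G$ to $\SW(k)$ determines a commuting pair on $G$.
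\end{proposition}

\begin{proof}
Take $\pi_0$ in Constructions \ref{con:F} and \ref{con:V}. In the category of commutative groups over $\Lambda$, the two projections and the addition $G\times G\to G$ are morphisms, as are the maps to and from the trivial group. So $F$ and $V$ commute with them. The projections show that the operators on $A\otimes A$ are $F\otimes F$ and $V\otimes V$. The other maps then give the compatibility with the comultiplication and the counit, and the semilinearity. By \eqref{eq:reduction}, $V$ reduces to $\bar V$. Finally, $V$ is an $\Einf$-map between flat $\Sph_p$-algebras, so it commutes with $F$.
\end{proof}

\section{Groups with a commuting pair}

This section is purely algebraic. We fix a group $G=\Spf A$ over $W(k)$ with a commuting pair $(F,V)$.

\subsection{The multiplicative part splits off}

\begin{proposition}\label{prop:split}
We have $G\cong G'\times G''$, where $G'_k$ is of multiplicative type, $G''_k$ is unipotent, and $G''$ has a commuting pair.
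\end{proposition}

\begin{proof}
Call a module $N$ over the twisted polynomial ring $W(k)[V;\sigma^{-1}]$ \emph{locally finite} if it is a union of submodules of finite length over $W(k)$. This ring is left noetherian, so extensions of locally finite modules are locally finite. The module $\bar A$ is locally finite by Review \ref{review}, hence so is each $A/p^r$.

By Fitting's lemma, a locally finite module is uniquely a direct sum of a submodule on which $V$ is bijective and one on which $V$ is locally nilpotent. Let $e_N$ be the projection on the first. It commutes with all semilinear maps that commute with $V$. For the operator $V\otimes V$ on a tensor product we have $e_{N\otimes N'}=e_N\otimes e_{N'}$.

The structure maps of the Hopf algebra $A/p^r$ commute with $V$. Passing to the limit over $r$, we therefore get an idempotent Hopf algebra endomorphism $e$ of $A$ which commutes with $F$ and $V$. The orthogonal idempotents $e$ and $1-e$ of the ring $\mathrm{End}(G)$ give a decomposition $G=G'\times G''$. The rings of $G'$ and $G''$ are retracts of $A$, so they are $p$-complete and $p$-torsion-free, and they are stable under $F$ and $V$. By Review \ref{review}(2), the reduction of $e$ is the projection on the factor of multiplicative type.
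\end{proof}

\subsection{The unipotent part is perfect}

We now assume that $G_k$ is unipotent. Let $I=\ker\varepsilon$, and define $\delta\colon A\to A$ by $F(a)=a^p+p\,\delta(a)$. Note that $\delta(I)\subset I$.

\begin{lemma}\label{lem:reduced}
The ring $\bar A$ is reduced.
\end{lemma}

\begin{proof}
Apply Review \ref{review}(3) to the Frobenius of $\bar A$. It is enough to show that a primitive element $\bar x$ with $\bar x^p=0$ is zero. Choose a lift $x\in A$ and write
\[
x^p=pw,\qquad \Delta^{(p)}(x)=x_{(1)}+\dots+x_{(p)}+pc .
\]
Then $p\,\Delta^{(p)}(w)\equiv(x_{(1)}+\dots+x_{(p)})^p \pmod{p^2}$. Dividing by $p$ gives
\[
\Delta^{(p)}(\bar w)=\bar w_{(1)}+\dots+\bar w_{(p)}+C(\bar x_{(1)},\dots,\bar x_{(p)}).
\]
By Lemma \ref{lem:carry}, $\bar V(\bar w)=-\bar x$ and $V(x)\in pA$. Since $V$ is a ring map, $pV(w)=V(x)^p\in p^pA$. Hence $V(w)\in pA$ and $\bar x=0$.
\end{proof}

The next step is the usual rigidity of maps of $\delta$-rings with reduced reduction. It is the only place where we need $F$ and $V$ to commute in the unipotent case.

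\begin{lemma}\label{lem:FV}
We have $FV=[p]$ on $A$.
\end{lemma}

\begin{proof}
The ring maps $f=FV$ and $g=[p]$ commute with $F$ and agree modulo $p$. Suppose they agree modulo $p^r$, where $r\geq1$, and write $f(a)-g(a)=p^rc$. Then
\[
p^rF(c)=f(Fa)-g(Fa)=\big(f(a)^p-g(a)^p\big)+p\big(f(\delta a)-g(\delta a)\big)\in p^{r+1}A .
\]
So $\bar c^{\,p}=0$, and $\bar c=0$ by Lemma \ref{lem:reduced}. Thus $f$ and $g$ agree modulo every power of $p$.
\end{proof}

\begin{proposition}\label{prop:perfect}
The ring $\bar A$ is perfect.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:reduced} and Review \ref{review}(4), $\bar A$ is a filtered union of smooth $k$-algebras. So its cotangent complex is a flat module in degree zero. Pull back the cotangent complex of $A/p^2$ over $W_2(k)$ along the counit. The result is a connective complex of $W_2(k)$-modules whose derived reduction to $k$ is discrete, so it is a flat module in degree zero. This shows that
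\[
\omega=I/(I^2+p^2I)
\]
is flat over $W_2(k)$.

Let $x\in I$. The class of $[p](x)$ in $\omega$ is $px$. The class of $F(Vx)=(Vx)^p+p\,\delta(Vx)$ is $p\,\delta(Vx)$. By Lemma \ref{lem:FV}, the class of $x-\delta(Vx)$ is killed by $p$, and by flatness it is divisible by $p$. With $\mathfrak a=I^2+pI$, this says
\begin{equation}\label{eq:key}
x\equiv\delta(Vx)\pmod{\mathfrak a}\qquad\text{for all }x\in I .
\end{equation}

Next, $\delta(\mathfrak a)\subset\mathfrak a$. This follows from the identities, for $x,y\in I$,
\begin{gather*}
\delta(x+y)=\delta x+\delta y-C(x,y),\qquad
\delta(xy)=x^p\delta y+y^p\delta x+p\,\delta x\,\delta y,\\
\delta(px)=(1-p^{p-1})x^p+p\,\delta x .
\end{gather*}
So \eqref{eq:key} shows that $Vx\in\mathfrak a$ implies $x\in\mathfrak a$. As $G_k$ is unipotent, every $x\in I$ satisfies $V^mx\in pI$ for some $m$. We conclude that $I=\mathfrak a$.

Thus the cotangent space of $G_k$ at the identity vanishes, and by translation $\Omega^1_{\bar A/k}=0$. Every element of $\bar A$ therefore has zero differential in some smooth subalgebra, where it is a $p$-th power. The Frobenius of $\bar A$ is surjective, and it is injective by Lemma \ref{lem:reduced}.
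\end{proof}

\section{The classification theorem}

\subsection{Construction of lifts}

\begin{proposition}\label{prop:lifts}
Let $G=\Spf A$ be a group over $W(k)$. If $G_k$ is perfect, or of multiplicative type, then $G$ lifts to a flat strictly commutative group over $\SW(k)$.
\end{proposition}

\begin{proof}
Suppose $\bar A$ is perfect. Then $A=W(\bar A)$ as a Hopf algebra. The functor sending a lattice $L$ to the spherical Witt vectors of the ring of functions on $\Hom(L,G_k)$ is the required lift.

Suppose $G_k$ is of multiplicative type. Its Cartier dual is a commutative \'etale group scheme $X=\coprod_o\Spec k_o$, with each $k_o$ finite over $k$. As a coalgebra, $\bar A=\bigoplus_ok_o^\vee$.

We first check that $A$ is determined by $X$. The dual of $A$ is a $p$-complete commutative ring with reduction $\prod_ok_o$, so the idempotents of the factors lift uniquely to it. They act on $A$ by orthogonal projections, whose images $A_o$ are subcoalgebras. The map $\bigoplus A_o\to A$ is an isomorphism, because it is so modulo $p$. The dual of $A_o$ is a flat lift of $k_o$, hence equals $W(k_o)$. Since finite \'etale algebras and their maps lift uniquely, the functor $X\mapsto\bigoplus W(k_o)^\vee$ from \'etale $k$-schemes to coalgebras is fully faithful. It takes products to tensor products. So the multiplication of $A$ is the one induced by the group law of $X$.

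Now send a finite \'etale $k$-scheme $\Spec B$ to the $\SW(k)$-linear dual of $\SW(B)$. This functor is symmetric monoidal. Its extension by filtered colimits is a symmetric monoidal functor $\mathcal C$ from \'etale $k$-schemes to flat $\SW(k)$-modules. It takes commutative group objects to $\Einf$-algebras, and direct sums of groups to coproducts. The functor $L\mapsto\mathcal C(X\otimes L)$ is a strictly commutative lift of $G$.
\end{proof}

\subsection{Proof of Theorem \ref{thmA}}\label{sec:proofA}

The implication (ii)$\Rightarrow$(i) is immediate, and (i)$\Rightarrow$(iii) is Proposition \ref{prop:pair}. Propositions \ref{prop:split} and \ref{prop:perfect} give (iii)$\Rightarrow$(iv). Proposition \ref{prop:lifts} gives (iv)$\Rightarrow$(ii), since a product of lifts is a lift of the product. The group $\Witt_k$ is unipotent, and its ring of functions is a polynomial ring, which is not perfect. So $\Witt$ does not satisfy (iv). \qed

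\section{Witt vectors over truncated spheres}\label{sec:truncated}

By Joyal's theorem \cite{Joyal}, the ring of functions on $\Witt$ is the free $\delta$-ring
\[
\Z\{x\}=\Z[x_0,x_1,\dots],\qquad x_i=\delta^i(x),
\]
and the comultiplication is the map of $\delta$-rings for which $x$ is primitive.

\subsection{Existence below the stem $b$}\label{sec:existence}

\begin{proposition}\label{prop:exists}
If $n<b$, then $\Witt$ lifts to a flat commutative group over $\tau_{\leq n}\Sph_p$.
\end{proposition}

\begin{proof}
Let $E=L_{K(1)}\Sph$ if $p$ is odd, and let $E$ be $2$-complete real $K$-theory if $p=2$. Then $\pi_0E=\Z_p$, and $\Sph_p\to E$ is an isomorphism on $\pi_i$ for $0\leq i<b$. For odd $p$ this is the statement that $\beta_1$ is the first element in the cokernel of $J$ \cite[1.1.13, 1.1.14]{Ravenel}. So it is enough to lift $\Witt$ to $\tau_{\geq0}E$, and then extend scalars to $\tau_{\leq n}\tau_{\geq 0}E\simeq\tau_{\leq n}\Sph_p$.

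Let $P^{\langle m\rangle}$ be the free $K(1)$-local $\Einf$-$E$-algebra on the $E$-module $E^{m}$ of pointed maps from $\langle m\rangle$ to $E$. This is a functor on $\Fin^{\mathrm{op}}$. The ring $\pi_0$ of a $K(1)$-local $\Einf$-ring is naturally a $\delta$-ring. By the theorem of McClure and Hopkins (\cite[Chapter IX]{BMMS}, \cite{Hopkins}), $P^{\langle m\rangle}$ is the $p$-completed free $E$-module on the monomial basis of the free $\delta$-ring on $m$ generators.

Each $\pi_iE$ is a finitely generated $\Z_p$-module, so the homotopy groups of a completed sum of copies of $E$ are the completed sums of the $\pi_iE$. Hence $\tau_{\geq0}P^{\langle m\rangle}$ is flat over $\tau_{\geq0}E$, on the same basis. The Segal maps take bases to bases, so they are equivalences. The comultiplication on $\pi_0P^{\langle1\rangle}$ is a map of $\delta$-rings for which the generator is primitive. So $\tau_{\geq0}P^\bullet$ lifts $\Witt$.
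\end{proof}

\subsection{A power operation}

The space $B\Sigma_p$ is $p$-locally $(2p-4)$-connected in the stable sense. Let $\iota$ generate the $p$-local group $\pi_{2p-3}\Sigma^\infty B\Sigma_p\cong\Z/p$. By the Kahn--Priddy theorem \cite{KP}, the transfer to the trivial group takes $\iota$ to a generator $\mathrm{tr}(\iota)$ of $\pi_{2p-3}\Sph_p\cong\Z/p$. We put $\alpha=\mathrm{tr}(\iota)/(p-1)!$. Up to a unit this is $\alpha_1$ for odd $p$, and it is $\eta$ for $p=2$.

\begin{construction}
Let $B$ be a $p$-complete $\Einf$-ring and $x\in\pi_0B$. The $p$-th extended power of $x$, followed by multiplication, is a map $P(x)\colon\Sigma^\infty_+B\Sigma_p\to B$. We set
\[
\theta(x)=P(x)\circ\iota\in\pi_{2p-3}B .
\]
This operation commutes with $\Einf$-maps.
\end{construction}

The next formulas are classical (see \cite[Chapter V]{BMMS}). We recall the proof in order to fix the normalization.

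\begin{lemma}\label{lem:theta}
For $x,y\in\pi_0B$ we have
\[
\theta(x+y)=\theta(x)+\theta(y)+\alpha\, C(x,y),\qquad\qquad \theta(xy)=x^p\theta(y)+y^p\theta(x).
\]
\end{lemma}

\begin{proof}
The map $P(x+y)$ is the sum, over $0\leq i\leq p$, of the transfers from $\Sigma_i\times\Sigma_{p-i}$ of the products of the extended powers of $x$ and $y$. For $0<i<p$ this subgroup has order prime to $p$. The corresponding term is then $x^iy^{p-i}/(i!\,(p-i)!)$ times the transfer to the trivial group. These terms add up to $C(x,y)\,\mathrm{tr}/(p-1)!$, which gives the first formula.

The map $P(xy)$ is the product of $P(x)$ and $P(y)$ composed with the diagonal of $B\Sigma_p$. The diagonal takes $\iota$ to $\iota\otimes1+1\otimes\iota$, because the smash square of $\Sigma^\infty B\Sigma_p$ has no $p$-local homotopy below degree $4p-6$. This gives the second formula.
\end{proof}

\subsection{The obstruction}

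Over a truncated sphere the map $D$ is no longer an equivalence, so there is no Verschiebung. We still have the map $v$, and the next lemma shows that its target is large enough.

\begin{lemma}\label{lem:root}
If $n\geq b$, the image of $\alpha$ in $\pi_{2p-3}\big((\tau_{\leq n}\Sph_p)^{tC_p}\big)$ is not zero.
\end{lemma}

\begin{proof}
Let $L_{-N}$ be the stunted lens spectrum with one cell in each dimension $\geq-N$. For a spectrum $X$ with trivial action, $X^{tC_p}\simeq\lim_N\Sigma L_{-N}\otimes X$ \cite[16.1]{GM}.

The Mahowald invariant of $\alpha$ is $\nu$ for $p=2$ and $\beta_1$ for odd $p$ (\cite{MR}, and \cite{Behrens} for $p=3$). In particular it lies in the stem $b$. By the definition of this invariant, the image of $\alpha$ in $\pi_{2p-3}\Sigma L_{-N}$ is not zero for $N=b-2p+4$.

The fiber of $\Sigma L_{-N}\to\Sigma L_{-N}\otimes\tau_{\leq n}\Sph_p$ has homotopy only in degrees $\geq n+2-N\geq 2p-2$. So this map is injective on $\pi_{2p-3}$, and $\alpha$ has nonzero image in its target.
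\end{proof}

\begin{proposition}\label{prop:notexists}
Let $G=\Spf A$ be a group over $\Z_p$. Suppose that $A$ is the $p$-completion of a polynomial ring $\Z_p[x_0,x_1,\dots]$ and that $x_0$ is primitive. If $n\geq b$, then $G$ has no lift to $\tau_{\leq n}\Sph_p$. This applies to $G=\Witt$.
\end{proposition}

\begin{proof}
Let $\Lambda=\tau_{\leq n}\Sph_p$ and suppose that $R$ is a lift. We will compute $v(\theta(x_0))$ in two ways.

\smallskip
\emph{Step 1: the target of $v$.} Let $K_*=\pi_*\Lambda^{tC_p}$, and let $\mathfrak m$ be the kernel of the ring map $K_0\to\pi_0\Z_p^{tC_p}=\Fp$. The Postnikov filtration of $\Lambda$ is finite and multiplicative, and the Tate construction is exact and lax monoidal. So $\mathfrak m$ is a nilpotent ideal.

The monomials $x^m$ in the $x_i$ are a basis of $R$ over $\Lambda$. Since $\Lambda$ is bounded and $BC_p$ has finite skeleta, the Tate construction commutes with sums of copies of $\Lambda$. So \eqref{eq:T} shows that $T(R)$ is the free $\Lambda^{tC_p}$-module on the classes $D(x^m)$. No completion is needed here, as $p$ is nilpotent in $K_0$. Because $D$ is a ring map, we get a polynomial ring
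\[
\pi_*T(R)=K_*[X_0,X_1,\dots],\qquad X_i=D(x_i).
\]
By \eqref{eq:reduction}, for $a\in A$ the reduction of the polynomial $v(a)$ modulo $\mathfrak m$ is $\bar V(\bar a)$, written in the variables $X_i$. For $z\in\pi_*T(R)$ we let $\lambda(z)\in K_*$ be the coefficient of the monomial $X_0$ in $z$.

\smallskip
\emph{Step 2: applying $\theta$ first.} Since $R$ is flat and $n\geq 2p-3$, multiplication by $\alpha$ identifies $\bar A$ with $\pi_{2p-3}R$, and likewise for $R^{\otimes_\Lambda p}$. Write $\theta(x_0)=\alpha y$ with $y\in A$. The operation $\theta$ commutes with $\Delta^{(p)}$, and $x_0$ is primitive. So Lemma \ref{lem:theta} gives
\[
\Delta^{(p)}(\bar y)=\bar y_{(1)}+\dots+\bar y_{(p)}+C\big((\bar x_0)_{(1)},\dots,(\bar x_0)_{(p)}\big).
\]
By Lemma \ref{lem:carry}, $\bar V(\bar y)=-\bar x_0$. Hence $u=\lambda(v(y))$ is congruent to $-1$ modulo $\mathfrak m$, so it is a unit of $K_0$, and
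\begin{equation}\label{eq:first}
\lambda\big(v(\theta x_0)\big)=\alpha u .
\end{equation}

\smallskip
\emph{Step 3: applying $v$ first.} We have $\bar V(\bar x_0)=0$. So $v(x_0)$ is a finite sum $\sum_mc_mX^m$ with all $c_m\in\mathfrak m$. By Lemma \ref{lem:theta},
\[
\theta(v(x_0))=\sum_m c_m^p\,\theta(X^m)+\sum_m\theta(c_m)X^{pm}+\alpha\, C\big((c_mX^m)_m\big).
\]
In the first sum, $\theta(X^m)=D(\theta(x^m))$ is a multiple of $\alpha$, because $\theta(x^m)$ is. In the second, $\theta(c_m)$ lies in $K_*$, and no $X^{pm}$ equals $X_0$. In the last term the polynomial $C((c_mX^m)_m)$ has its coefficients in $\mathfrak m$. Therefore
\begin{equation}\label{eq:second}
\lambda\big(\theta(v(x_0))\big)=\alpha\mu\qquad\text{for some }\mu\in\mathfrak m .
\end{equation}

\smallskip
The map $v$ is an $\Einf$-map, so \eqref{eq:first} and \eqref{eq:second} agree. As $u-\mu$ is a unit, $\alpha=0$ in $K_{2p-3}$. This contradicts Lemma \ref{lem:root}.
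\end{proof}

Propositions \ref{prop:exists} and \ref{prop:notexists} together prove Theorem \ref{thmB}.

\begin{remark}\label{rem:Ga}
Step 2 uses only $n\geq 2p-3$, and it produces an element with nonzero Verschiebung. On $\Ga$ the Verschiebung kills the augmentation ideal, so $\Ga$ does not lift to $\tau_{\leq 2p-3}\Sph_p$. This is a form of Lurie's obstruction. The Witt vectors contain the element $y$ that $\Ga$ lacks, and it is this element that causes the contradiction at the stem $b$. Proposition \ref{prop:notexists} also applies to the big Witt vectors, whose ring of functions is the Hopf algebra of symmetric functions.
\end{remark}

\section{Applications and complements}\label{sec:complements}

In this section nothing is completed unless we say so. We call a connective $\Einf$-ring $B$ \emph{flat over $\Sph$} if $B\otimes\Z$ is discrete and torsion-free. Flat commutative groups over $B$ are defined as in Notation \ref{notation}, using connective $\Einf$-$B$-algebras $R$ for which $R\otimes_B\pi_0B$ is discrete and flat over $\pi_0B$.

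\subsection{Groups over the integers}\label{sec:integers}

\begin{corollary}\label{cor:Z}
Let $G=\Spec A$ be a flat affine commutative group scheme over $\Z$. Then $G$ lifts to a flat commutative group over $\Sph$ if and only if, for every prime $p$, the $p$-adic completion of $G$ satisfies condition \textup{(iv)} of Theorem \ref{thmA}. In that case it has a strictly commutative lift.
\end{corollary}

\begin{proof}
The $p$-completion of a lift of $G$ is a lift of the $p$-adic completion of $G$. So the condition is necessary.

Conversely, choose for each $p$ a strictly commutative lift $L\mapsto R_p(L)$ of the $p$-adic completion. Let $A(L)$ be the ring of functions on $\Hom(L,G)$. For $i>0$ the group $\pi_i\prod_pR_p(L)$ is killed by the order of $\pi_i\Sph$. So the rationalization of $\prod_pR_p(L)$ is the discrete ring $\Q\otimes\prod_pA(L)^\wedge_p$. It receives a map from $\Q\otimes A(L)$, naturally in $L$, and we can form
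\[
R(L)=\big(\Q\otimes A(L)\big)\times_{\Q\otimes\prod_pR_p(L)}\prod_pR_p(L).
\]
By the arithmetic square for the torsion-free group $A(L)$, this $\Einf$-ring is connective and $\pi_0R(L)=A(L)$. Its rationalization is $\Q\otimes A(L)$ and its $p$-completion is $R_p(L)$. So its rational and mod $p$ homology are concentrated in degree zero, and $R(L)\otimes\Z\simeq A(L)$. Equivalences of connective spectra are detected in homology, so $L\mapsto R(L)$ preserves finite coproducts.
\end{proof}

For example, the ring of integer-valued polynomials has perfect reduction at every prime, so its spectrum is a model of $\Ga$ over $\Q$ that lifts to $\Sph$. The divided power hull of $\Ga$ at the origin and the truncated Witt vector groups do not lift.

\subsection{Other flat bases}\label{sec:bases}

\begin{corollary}\label{cor:bases}
Let $B$ be flat over $\Sph$, let $R$ be a flat commutative group over $B$, and let $G=\Spec\pi_0R$. For every ring map from $\pi_0B$ to a perfect field $k$ of characteristic $p$, the fiber $G_k$ is the product of a group of multiplicative type and a perfect group. In particular, if $\Witt$ lifts to $B$, then $p$ is invertible in $B$.
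\end{corollary}

\begin{proof}
Let $B_\infty$ be the $p$-completed colimit of $B^\wedge_p$ along the map $F$ of Construction \ref{con:F}. Its mod $p$ homology is the perfection $B'$ of $\pi_0B/p$. The resulting map $\SW(B')\to B_\infty$ is an isomorphism in mod $p$ homology, hence an equivalence. The given map to $k$ factors through $B'$, so it is induced by an $\Einf$-map
\[
B\longrightarrow B_\infty\simeq\SW(B')\longrightarrow\SW(k).
\]
The $p$-completion of $R\otimes_B\SW(k)$ is a flat commutative group over $\SW(k)$ with special fiber $G_k$, and Theorem \ref{thmA} applies to it. If $p$ is not invertible in $B$, then $\pi_0B$ has a map to a perfect field of characteristic $p$, which gives the last statement.
\end{proof}

\end{document}
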